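\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Non-vanishing of triple products of cusp forms on $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\ge 20$ the triple product period is non-zero on any three cuspidal representations of $\GL_n$ over a number field whose central characters multiply to one. It follows that products of forms from two fixed cuspidal representations suffice to approximate every cusp form with the appropriate central character.
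\end{abstract}

\keywords{Triple products, automorphic periods, Whittaker functions, nilpotent matrices}
\maketitle
\tableofcontents

Let $F$ be a number field with adele ring $\A$. Let $G=\GL_n$, with center $Z$, and put $[G]=Z(\A)G(F)\backslash G(\A)$. A basic problem about the product of two cusp forms is to decide which cuspidal representations occur in its spectral expansion. Given unitary cuspidal representations $\pi_1,\pi_2,\pi_3$ of $G(\A)$ whose central characters satisfy $\omega_1\omega_2\omega_3=1$, one therefore asks whether the period
\begin{equation}\label{period}\tag{A}
\mathcal P(f_1,f_2,f_3)=\int_{[G]}f_1(g)f_2(g)f_3(g)\,dg,\qquad f_j\in\pi_j,
\end{equation}
vanishes identically.

For $n=2$ the answer was conjectured by Jacquet and proved by Harris and Kudla \cite{HK}. The period is non-zero exactly when an invariant trilinear form exists at every place, a condition analysed by Prasad \cite{Pr}, and $L(\frac12,\pi_1\times\pi_2\times\pi_3)\neq0$. Ichino \cite{Ic} refined this to an exact formula.

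For $n\ge3$ this structure is missing. The group $G$ has no open orbit on the product of three flag varieties (see \cite{De}), and \eqref{period} violates the dimension equation satisfied by the usual Eulerian integrals \cite{Gi}. No $L$-value is known to govern it. The Burger--Sarnak method \cite{Ve} gives information on the local components in the spectrum of a product, but it does not isolate a prescribed $\pi_3$. We know of no $n\ge 3$ for which the question had been decided for arbitrary triples.

We settle it here for all $n\ge20$. The reason for non-vanishing is that in large rank the integral \eqref{period}, for suitable vectors, is dominated by a small region high in the cusp, where it can be computed.

\section{Statement of results}

Cuspidal representations are taken to be irreducible and unitary, and are realized on their smooth vectors.

\subsection{Triple products on $\GL_n$}

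\begin{thm}\label{main}
Let $n\ge20$. Let $\pi_1,\pi_2,\pi_3$ be any cuspidal representations of $\GL_n(\A)$ with $\omega_1\omega_2\omega_3=1$. Then $\mathcal P$ is not identically zero on $\pi_1\times\pi_2\times\pi_3$.
\end{thm}

Thus the central character is the only obstruction. No hypothesis is made on ramification, temperedness or the archimedean components.

\begin{cor}\label{dense}
Let $n\ge20$, and let $\pi_1,\pi_2$ be cuspidal representations of $\GL_n(\A)$. The closed span in $L^2([G],\omega_1\omega_2)$ of the products $f_1f_2$, with $f_1\in\pi_1$ and $f_2\in\pi_2$, contains the whole cuspidal subspace.
\end{cor}

\begin{remark}
Theorem \ref{main} is false for $n=2$. We do not settle the range $3\le n\le19$, and we have no reason to believe that $20$ is optimal.
\end{remark}

\subsection{Lower bounds on triple products}
Put
\[
r=n-1,\qquad d=\frac{n(n-1)}2,\qquad h=\sum_{i=1}^{r}i(n-i)=\frac{n^3-n}{6}.
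\]
Theorem \ref{main} follows from a quantitative statement in the depth aspect.

\begin{thm}\label{large}
Let $n$ and $\pi_1,\pi_2,\pi_3$ be as in Theorem \ref{main}. Fix a finite place $\p$, with residue field of order $q$, and put $T=q^{2l}$. For all large integers $l$ there are non-zero factorizable vectors $f_j\in\pi_j$ such that
\[
|\mathcal P(f_1,f_2,f_3)|\gg T^{\frac h2-\frac{5d}4-\frac r2}\,\|f_1\|_2\|f_2\|_2\|f_3\|_2 .
\]
Their components away from $\p$ do not depend on $l$, and at $\p$ they are fixed by the principal congruence subgroup of level $\p^{2l+O(1)}$. The implied constants depend on $\p$ and the $\pi_j$.
\end{thm}

The exponent equals $(n-1)(2n^2-13n-12)/24$.

Large values of cusp forms coming from Whittaker functions were found in the level aspect on $\GL_2$ by Templier \cite{Te}. Brumley and Templier \cite{BT} found them for spherical forms on $\GL_n$, with an exponent cubic in $n$. Two of their techniques appear below: locating the support of a Whittaker function by a moment map condition, and comparing the modulus character with a Rankin--Selberg integral. Upper bounds for spherical forms are given in \cite{BHM}. These works concern the size of a single form, whereas \eqref{period} has no positivity and requires an asymptotic formula. Our test vectors are of the type introduced by Rodier \cite{Ro}. They are microlocalized in the sense of Nelson and Venkatesh \cite{NV}.

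\section{Outline of proofs}

\subsection{The main term}
We choose regular nilpotent matrices $\xi_1,\xi_2,\xi_3$ with sum zero, each vanishing below the subdiagonal. By averaging a fixed cusp form at $\p$ we obtain $f_j\in\pi_j$ microlocalized at $\xi_j$, at frequency $T$. This form is bounded. It has size $1$ on a set where all simple roots have size $T$, and there a single term of its Whittaker expansion dominates. Since $\xi_1+\xi_2+\xi_3=0$, the leading phases cancel. This region contributes
\[
\M=T^{-h-(d+r)/2}
\]
times an Euler product of integrals of three local Whittaker functions. The same construction, carried out locally, shows that every Euler factor can be made non-zero.

\subsection{The remainder}
We have $\|f_j\|_2^2\ll T^{-h+d/2}$. A compact part of $[G]$ therefore contributes $T^{-3h/2+O(n^2)}$, which is smaller than $\M$ for large $n$. The difficulty lies in the intermediate regions. Lowering the first or last simple root from $T$ to $1$ gains only about $T^{-n/2}$, and near the top no power of $T$ may be lost at all.

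Two devices deal with this. First, the pair $(\xi_1,\xi_2)$ is chosen to be rigid (\S\ref{s:rigid}). As soon as five consecutive simple roots in the interior of the Dynkin diagram are large, rigidity confines $f_1f_2$ to a small $\p$-adic set. Second, on that set we unfold the mean square of $f_j$ outwards from these roots towards both ends of the diagram (\S\ref{s:estimates}). When the five roots are not all large, the ordinary Rankin--Selberg integral suffices.

\section{Notation and preliminaries}

We assume $n\ge20$ throughout.

\subsection{Roots and flags}
Identify $F^n$ with $F[x]/(x^n)$, and index rows and columns by $0,\dots,n-1$. Let $V_i$ be the span of $1,x,\dots,x^{i-1}$. The stabilizer of the flag $(V_i)$ is the upper triangular group $B=NA$. Let $\n$ be the Lie algebra of $N$, and $U_i$ the unipotent radical of the stabilizer of $V_i$. The simple roots are $\alpha_i(a)=a_{i-1}/a_i$ for $1\le i\le r$.

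Over a completion of $F$, or over $\A$, write $g=ua\kappa$ for an Iwasawa decomposition, with $\kappa$ in the standard maximal compact subgroup $K$. Put $y_i(g)=|\alpha_i(a)|$. The invariant measure on $ZN\backslash G$ is $\delta^{-1}da\,d\kappa$, where $\delta=\prod y_i^{i(n-i)}$. Set
\[
i^*=\min(i,n-i),\qquad \sigma_i=\tfrac12\big(i(n-i)-i^*\big).
\]
We write $E_{a,b}$ for the elementary matrices, $H^-$ for the strictly lower triangular part of a matrix $H$, and $\s$ for the space of lower triangular matrices of trace zero. Thus $\dim\s=d+r$. Fix a non-trivial character $\psi$ of $F\backslash\A$. Right translation is denoted by $R$.

\subsection{Whittaker functions}\label{s:whit}
Let $k$ be a completion of $F$, and let $W$ lie in the smooth Whittaker model of an irreducible unitary generic representation of $G(k)$. We use four known facts.

\smallskip\noindent
(W1) For every $M$ one has $W(g)\ll_M\prod_i y_i^{\sigma_i}(1+y_i)^{-M}$. If $k$ is non-archimedean, then $W(g)=0$ unless all $y_i\ll1$. This combines the asymptotics of Whittaker functions (\cite{LM1}, \cite[\S15.2]{Wa}) with the fact that the exponents of a unitary generic representation lie in $(-\frac12,\frac12)$ and sum to zero \cite{Ta,Vo}.

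\smallskip\noindent
(W2) For the local components of a fixed cuspidal representation, at almost all places, the normalized spherical function is supported on $\{y_i\le1\text{ for all }i\}$ and is bounded by $\prod y_i^{\sigma_i}$. This follows from Shintani's formula \cite{Shi} and the bound $\frac12-\frac1{n^2+1}$ of \cite{LRS}. The saving over $\frac12$ absorbs the dimension of the representation of $\GL_n(\mathbb C)$, which is at most $2^{n\sum l_i}$ if the highest weight has coordinates $l_i$ in the fundamental weights.

\smallskip\noindent
(W3) If $k$ is non-archimedean, the integrals over $ZN\backslash G$ of $|W|^2\prod y_i^{i}$ and of $|W|^2\prod y_i^{n-i}$ are constant multiples of the invariant form $\|W\|^2$. This is Bernstein's theorem \cite{Be}, applied to the representation and its contragredient.

\smallskip\noindent
(W4) If $k$ is non-archimedean and $\chi$ is a non-degenerate character of $N(k)$, then $\int_{N'}\langle R(u)W,W\rangle\overline{\chi(u)}\,du$ takes the same value for all sufficiently large compact open subgroups $N'\subset N(k)$ \cite[Proposition 2.3]{LM2}.

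\smallskip
Let $\A^\p$ denote the adeles away from $\p$. Since $3\sigma_i-i(n-i)\ge8$, it follows from (W1) and (W2) that a Whittaker function $W^\p$ on $G(\A^\p)$ attached to a cuspidal representation satisfies
\begin{equation}\label{conv}
\int_{(ZN\backslash G)(\A^\p)}|W^\p|^3<\infty,\qquad
\int_{(ZN\backslash G)(\A^\p)}|W^\p|^2\prod_i y_i^{s_i}<\infty\quad\text{if all } s_i>i^*+1 .
\end{equation}

\subsection{Reduction theory}\label{s:red}
For $c>0$ let $\Y_c$ be the subset of $Z(\A)B(F)\backslash G(\A)$ on which all $y_i\ge c$. It has finite volume. The map $\Y_c\to[G]$ has fibers of bounded size, is surjective for small $c$, and is injective for large $c$. Every point of $\Y_c$ is represented by $a_\infty\omega$, where $\omega$ lies in a fixed compact set and $a_\infty$ is a positive real diagonal matrix, embedded diagonally at the archimedean places. See \cite{Bo} and \cite[I.2]{MW}.

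We also recall that the number of $t\in F$ with $|t|_v\le C_v$ for all $v$ is $O(1+\prod C_v)$.

\section{Reduction to estimates in the cusp}

\subsection{Three nilpotent matrices}
Let $e=\sum E_{a+1,a}$ be multiplication by $x$, and let $E=E_{9,8}$. Let $a_*$ be the multiple of $3$ in $\{n-7,n-6,n-5\}$, so that $a_*\ge15$. Put
\[
X=\sum_{a=0,3,\dots,a_*-3}2^aE_{a,a+5}+2^{a_*}E_{a_*,n-1},\qquad b=Xe-eX.
\]
Comparing indices modulo $3$ gives $X^2=XeX=XE=EX=0$. Define
\[
(e_1,e_2,e_3)=(e,\ e+E,\ -2e-E),\qquad (u_1,u_2,u_3)=(1,\ 1+X,\ 1+\tfrac12X),
\]
and $\xi_j=\Ad(u_j)e_j$. Then
\[
\xi_1=e,\qquad \xi_2=e+E+b,\qquad \xi_3=-2e-E-b .
\]
In particular $\xi_j^-=e_j$ and $\xi_1+\xi_2+\xi_3=0$. The characters $\psi_j(u)=\psi(\tr(e_ju))$ of $N$ are non-degenerate, and $\psi_1\psi_2\psi_3=1$.

\subsection{Local test vectors}
Let $k$ be a completion of $F$. Let $\tau$ tend to $0$ through powers of a uniformizer $\varpi$, or through positive reals if $k$ is archimedean. Put
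\[
T=|\tau|^{-2},\qquad \M=T^{-h-(d+r)/2},\qquad a_\tau=\operatorname{diag}(1,\tau^2,\dots,\tau^{2r}).
\]
Thus $y_i(a_\tau)=T$. For $\theta\in C_c^\infty(\n(k))$ define the operator
\[
\Pi_{j,\tau}^\theta=\int_{\n(k)}\theta(Y)\,\overline{\psi_j(a_\tau u_Ya_\tau^{-1})}\,R(u_Ya_\tau^{-1})\,dY,\qquad u_Y=u_j\exp(\tau Y).
\]
Let $\W_j$ be the $\psi_j$-Whittaker model of the component of $\pi_j$ at $k$. By (W1) the integral
\[
\ell(W_1,W_2,W_3)=\int_{(ZN\backslash G)(k)}W_1W_2W_3,\qquad W_j\in\W_j,
\]
converges absolutely.

\begin{prop}\label{local}
Let $W_j\in\W_j$ satisfy $W_j(1)=1$. One can choose $\theta$ so that the functions $W_{j,\tau}=\Pi^\theta_{j,\tau}W_j$ satisfy
\[
\ell(W_{1,\tau},W_{2,\tau},W_{3,\tau})=(c_k+o(1))\M,\qquad c_k\ne0 .
\]
If $k$ is non-archimedean, then moreover $\|W_{j,\tau}\|^2\ll T^{-h+d/2}$, and there is a fixed lattice $\Lambda=\varpi^{m}M_n(\mathcal O_k)$ such that, for small $\tau$,
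\begin{equation}\label{eigen}
R(\exp\tau H)W_{j,\tau}=\psi(\tau^{-1}\tr(\xi_jH))\,W_{j,\tau}\qquad(H\in\Lambda).
\end{equation}
\end{prop}

\subsection{Global test vectors}
By (W2), at almost all places $v$ the local integral $\ell_v$ of the three normalized spherical functions is $1+O(q_v^{-8})$. We use these functions outside a large finite set of places. At the remaining places $v\ne\p$ we use Proposition \ref{local} to fix vectors with $\ell_v\ne0$. This gives Whittaker functions $W_j^\p$ on $G(\A^\p)$ with
\[
\ell^\p=\int_{(ZN\backslash G)(\A^\p)}W_1^\p W_2^\p W_3^\p\ne0 .
\]
At $\p$ choose $W_j$ and $\theta$ as in Proposition \ref{local}, and let $\tau=\varpi^l$. Let $\varphi_j\in\pi_j$ be the cusp form with $\psi_j$-Whittaker function $W_j^\p W_j$, and put
\[
f_j=\Pi^\theta_{j,\tau}\varphi_j .
\]
Its Whittaker function is $W_{f_j}=W_j^\p W_{j,\tau}$. Let $\Y^{\rm top}=\Y_{T^{9/10}}$.

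\begin{prop}\label{top}
With compatible Haar measures, $\int_{\Y^{\rm top}}f_1f_2f_3=(c_{F_\p}\ell^\p+o(1))\M$ as $T\to\infty$.
\end{prop}

\begin{prop}\label{rest}
For every fixed $c>0$ we have $\int_{\Y_c\smallsetminus\Y^{\rm top}}|f_1f_2f_3|\ll T^{-1/20}\M$.
\end{prop}

\subsection{Deduction of the main results}
Take $c$ small and $T$ large. By \S\ref{s:red}, the set $\Y^{\rm top}$ embeds in $[G]$, and the complement of its image is covered by $\Y_c\smallsetminus\Y^{\rm top}$. Hence
\[
\mathcal P(f_1,f_2,f_3)=(c_{F_\p}\ell^\p+o(1))\M .
\]
By Schur's lemma $\|f_j\|_2^2\asymp\|W_{j,\tau}\|^2\ll T^{-h+d/2}$, and \eqref{eigen} gives the assertion on the level. This proves Theorems \ref{large} and \ref{main}.

For Corollary \ref{dense}, let $\mathcal H$ be the closed span of the products. It is $G(\A)$-invariant. Let $\pi$ be cuspidal with central character $\omega_1\omega_2$. By Theorem \ref{main} with $\pi_3=\overline\pi$, the orthogonal projection to $\mathcal H$ is non-zero on $\pi$. So $\mathcal H$ contains a copy of $\pi$. Multiplicity one holds in the discrete spectrum of $\GL_n$ \cite{Sha,JS,MW2}, so this copy is $\pi$ itself.\qed

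\section{Rigidity of the nilpotent triple}\label{s:rigid}

\subsection{An algebraic statement}
Put $\eta=\xi_2-\xi_1=E+b$.

\begin{lem}\label{rigid}
Let $\mathcal R$ be a field of characteristic zero, or the ring of dual numbers over such a field. Let $L_8\subset\dots\subset L_{12}$ be free direct summands of $\mathcal R[x]/(x^n)$, with $L_i$ of rank $i$. Suppose that $eL_i+\eta L_i\subset L_{i+1}$ for $8\le i\le11$. Then $L_i=V_i$ for $8\le i\le12$.
\end{lem}

\begin{proof}
The non-zero rows of $b$ are those of index $u\le a_*+1$ with $u\not\equiv2\pmod3$. Such a row has a single non-zero entry $\beta_u$, in a column $c(u)$. For $a=0,3,\dots,a_*$ we have $\beta_a=-\beta_{a+1}=2^a$; put $\beta_u=0$ for all other integers $u$. The function $c$ is strictly increasing, with largest value $n-1$. It satisfies $3\le c(u)-u\le5$, and $c(u)=u+4$ for $u<a_*$.

\smallskip
\emph{Step 1: orders of vanishing.} In this step we work over the residue field. Let $\Sigma_i$ be the set of $x$-adic orders of non-zero elements of $L_i$. It has $i$ elements. Draw forward arrows $a\to a+1$ and backward arrows $c(u)\to u$ on $\{0,\dots,n-1\}$. If a vector has order the source of an arrow, then its image under $e$, or under $\eta$, has order the target. Hence an arrow leaving $\Sigma_9$ goes from the element of $\Sigma_9\smallsetminus\Sigma_8$ to the element of $\Sigma_{10}\smallsetminus\Sigma_9$. So \emph{at most one arrow leaves $\Sigma_9$}.

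Say that a backward arrow crosses $i$ if $u<i\le c(u)$. Every $i$ in $[1,n-1]$ is crossed, and each of $n-9$ and $n-8$ is crossed by two arrows with different targets. Thus $\Sigma_9\ne[n-9,n)$. So exactly one forward arrow leaves $\Sigma_9$, no backward arrow does, and
\[
\Sigma_9=[o,o+a)\cup[n-s,n),\qquad a\ge1,\quad a+s=9,\quad o+a<n-s .
\]

Suppose $s>0$. An arrow crossing $n-s$ must end in $[o,o+a)$, which forces $o\ge n-13\ge7$. One of $o$ and $o+1$ is prime to $3$, and so is the source of a backward arrow ending below $o$. This forces $a=1$ and $s=8$. But then the two arrows crossing $n-8$ cannot both end in $\Sigma_9$. Hence $s=0$. If $o>0$, an arrow crossing $o$ leaves $\Sigma_9$. We conclude that $\Sigma_9=[0,9)$. The arrow $8\to9$ leaves this set, so $\Sigma_8=[0,8)$.

\smallskip
\emph{Step 2: a cyclic vector.} By Step 1, $L_i$ projects isomorphically to $\mathcal R[x]/(x^i)$ for $i=8,9$. Suppose this holds for $L_{i-1}\subset L_i$, with $xL_{i-1}\subset L_i$. Multiplication by $x$ sends the element of $L_{i-1}$ congruent to $x^{i-2}$ modulo $x^{i-1}$ to a generator of $L_i/L_{i-1}$. So the kernel $L_{i-2}$ of $x:L_{i-1}\to L_i/L_{i-1}$ projects isomorphically to $\mathcal R[x]/(x^{i-2})$. Descending, we reach $L_1=\mathcal Rz$ with $z=1+z_1x+z_2x^2+\cdots$. Then $L_i=zV_i$ for all $i\le12$.

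\smallskip
\emph{Step 3: $z=1$.} Write $z^{-1}=\sum\zeta_tx^t$, and let coefficients with negative index be zero. The matrix $C=z^{-1}\eta z$ has entries
\[
C_{a',a}=\zeta_{a'-9}\,z_{8-a}+\sum_u\beta_u\,\zeta_{a'-u}\,z_{c(u)-a}.
\]
By hypothesis $C_{a',a}=0$ whenever $a<i<a'$ for some $i\in[8,11]$. Assume $z_1=\dots=z_{t-1}=0$. Then $\zeta_1=\dots=\zeta_{t-1}=0$ and $\zeta_t=-z_t$. We show that $z_t=0$.

If $t\le5$, we use $\beta_{u+3}=8\beta_u$ for $-1\le u\le9$ to get
\[
0=C_{12,11-t}-8C_{9,8-t}=\zeta_3z_{t-3}-8z_t .
\]
The right side is $-9z_t$ for $t=3$, and $-8z_t$ otherwise.

If $6\le t\le13$, then $0=C_{9,13-t}=(\beta_9-\beta_{9-t})z_t$, and $\beta_9\ne\beta_{9-t}$.

If $14\le t\le n-1$, take the least $u$ with $c(u)\ge t$. Then $u\ge10$ and $0\le c(u)-t\le2$, so $0=C_{u,c(u)-t}=\beta_uz_t$.
\end{proof}

\subsection{A metric statement}
Let $k$ be a completion of $F$. Norms and distances are taken with respect to the usual absolute value when $k$ is archimedean. Fix a $K$-invariant metric on the Grassmannian, Riemannian or ultrametric according to $k$, and put $\rho(g)=\operatorname{dist}(g^{-1}V_9,V_9)$. For $g=ua\kappa$ put
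\[
D_j(g)=\|(\Ad(\kappa)\xi_j)^--\Ad(a^{-1})e_j\| .
\]
Let $\Delta(g)$ be the largest size of an entry of $\Ad(\kappa)\xi_1$ or $\Ad(\kappa)\xi_2$ in a position $(a',a)$ with $a<i<a'$ for some $i\in[8,11]$. Clearly $\Delta\ll D_1+D_2$.

\begin{lem}\label{metric}
\leavevmode
\begin{enumerate}
\item[(i)] We have $\rho(g)\ll\Delta(g)$.
\item[(ii)] If $\epsilon=\rho(g)+D_j(g)$ is sufficiently small for one value of $j$, then $g\in ZN\exp H$ with $H\in\s$ and $\|H\|\ll\epsilon$.
\item[(iii)] The map $H\mapsto([H,\xi_1]^-,[H,\xi_2]^-)$ is injective on $\s$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the compact manifold of flags $L_8\subset\dots\subset L_{12}$. The maps $L_i\to k^n/L_{i+1}$ induced by $\xi_1$ and $\xi_2$ form an analytic section of a vector bundle. By Lemma \ref{rigid} this section vanishes only at the standard flag, and its derivative there is injective. So its norm dominates the distance to that flag. Taking $L_i=\kappa^{-1}V_i$ gives (i).

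For (ii), the full flag $L_i=\kappa^{-1}V_i$ satisfies $\xi'L_i\subset L_{i+1}$ for all $i$, for some $\xi'=\xi_j+O(\epsilon)$. The subdiagonal entries of $\xi_j$ are non-zero. Hence, if $L_i$ is within $O(\epsilon)$ of $V_i$, then $L_{i+1}=L_i+\xi'L_i$ and $L_{i-1}=L_i\cap\xi'^{-1}L_i$, and these are within $O(\epsilon)$ of $V_{i+1}$ and $V_{i-1}$. Starting from $i=9$, we find $g=u'a'\kappa'$ with $\kappa'=1+O(\epsilon)$. The bound on $D_j$ then gives $\alpha_i(a')=1+O(\epsilon)$ for all $i$.

If $H$ lies in the kernel in (iii), then $D_1+D_2=O(t^2)$ at $\exp(tH)$ as $t\to0$. By (i) and (ii) we get $tH=O(t^2)$, so $H=0$.
\end{proof}

\section{Proof of Proposition \ref{local}}

If $k$ is non-archimedean, we take $\theta$ to be a multiple of the characteristic function of a lattice $\varpi^{-m'}\n(\mathcal O_k)$.

Let $H\in M_n(k)$ and $Y\in\n$ range over bounded sets, and put $H'=\Ad(u_j^{-1})H$. Then
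\[
H_Y:=\Ad(u_Y^{-1})H=H'-\tau[Y,H']+O(\tau^2).
\]
Write $\exp(\tau H_Y)=\nu\bar b$, with $\nu\in N$ and $\bar b$ lower triangular. We have
\begin{equation}\label{move}
\exp(\tau H)\,u_Ya_\tau^{-1}=u_Y\nu\,a_\tau^{-1}\cdot a_\tau\bar b a_\tau^{-1},\qquad a_\tau\bar ba_\tau^{-1}=1+O(\tau).
\end{equation}
Taylor expansion gives a quadratic form $Q_j$, independent of $\theta$, with
\begin{equation}\label{phase}
\psi_j(a_\tau\nu a_\tau^{-1})=\psi\big(\tau^{-1}\tr(\xi_jH)-\tr(Y[H',e_j])+Q_j(H)+O(\tau)\big).
\end{equation}

\subsection{Non-archimedean places}
If $H$ lies in a small enough lattice $\Lambda$ and $\tau$ is small, then \eqref{phase} equals $\psi(\tau^{-1}\tr(\xi_jH))$ for $Y\in\operatorname{supp}\theta$, and $a_\tau\bar ba_\tau^{-1}$ fixes $W_j$. The map $Y\mapsto Y'$ defined by $u_Y\nu=u_{Y'}$ is a translation plus $\tau$ times a bounded analytic map. It is therefore a measure-preserving bijection of $\operatorname{supp}\theta$. This change of variables proves \eqref{eigen}.

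Write $g=ua\kappa$ and apply \eqref{eigen} at the point $a_\tau g$, with $H=\Ad(\kappa^{-1})Y_0$ and $Y_0\in\n\cap\Lambda$. On any Whittaker function this translation multiplies the value at $a_\tau g$ by $\psi(\tau^{-1}\tr(\Ad(a^{-1})e_j\cdot Y_0))$. Comparing the two characters gives
\begin{equation}\label{supp}
W_{j,\tau}(a_\tau g)\ne0\quad\Longrightarrow\quad D_j(g)\ll|\tau| .
\end{equation}
In particular all $y_i\ll T$ on the support of $W_{j,\tau}$. Also $W_{j,\tau}\ll1$, since $W_j$ is bounded.

The groups $N_\tau=a_\tau\exp(\tau\operatorname{supp}\theta)a_\tau^{-1}$ exhaust $N(k)$ and have volume $\asymp T^{h-d/2}$. Up to a bounded scalar, $W_{j,\tau}$ is a translate of the orthogonal projection of $W_j$ to the $(N_\tau,\psi_j)$-equivariant vectors. So (W4) gives
\[
\|W_{j,\tau}\|^2\ll\frac1{\operatorname{vol}(N_\tau)}\int_{N_\tau}\langle R(u)W_j,W_j\rangle\overline{\psi_j(u)}\,du\ll T^{-h+d/2}.
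\]

\subsection{Archimedean places}
Let $\psi'$ be the differential of $\psi$, and put $\mathcal D_H=\tau R(H)-\tau^{-1}\psi'(\tr(\xi_jH))$. We claim that for bounded $H$ the function $\mathcal D_H\Pi^\theta_{j,\tau}W$ is a finite sum of terms $\Pi^{\theta'}_{j,\tau}W'$. Here $W'$ runs over a fixed finite set of derivatives of $W$, and $\theta'$ stays in a bounded subset of $C_c^\infty(\n)$.

Indeed, $R(H)R(u_Y)=R(u_Y)R(H_Y)$. Split $H_Y$ into its lower triangular part and its part in $\n$. The first stays bounded under $\Ad(a_\tau)$, so it gives terms of the stated form. The second, multiplied by $\tau$, acts as a vector field in $Y$ with uniformly smooth coefficients. We integrate by parts. The derivative of the character contributes $\tau^{-1}\psi'(\tr(e_jH_Y))$, which is $\tau^{-1}\psi'(\tr(\xi_jH))$ plus a uniformly smooth function of $Y$. This proves the claim.

Now write $g=ua\kappa$ and take $H=\Ad(\kappa^{-1})Y_0$ with $Y_0\in\n$. Then $\mathcal D_H$ multiplies the value at $a_\tau g$ of any Whittaker function by a scalar. For a suitable unit vector $Y_0$ this scalar has size $\gg D_j(g)/\tau$. Iterating the claim gives
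\begin{equation}\label{decay}
W_{j,\tau}(a_\tau g)\ll_M\Big(1+\frac{D_j(g)}\tau\Big)^{-M}\sum_{W'}\int_{\operatorname{supp}\theta}|W'(a_\tau g\,u_Ya_\tau^{-1})|\,dY .
\end{equation}
By (W1) the last sum is $O_M(1)$, and its norm in $L^3(ZN\backslash G)$ is $O_M(T^{h/3})$.

\subsection{The limit}
We have
\[
\ell(W_{1,\tau},W_{2,\tau},W_{3,\tau})=T^{-h}\int_{ZN\backslash G}\prod_jW_{j,\tau}(a_\tau g)\,dg .
\]
By \eqref{supp}, or by \eqref{decay} and H\"older's inequality, the set where $D_1+D_2$ exceeds a small constant contributes $O_M(T^{-M})$. On its complement, Lemma \ref{metric} lets us write $g=\exp(\tau H)$ with $H\in\s$ and $\|\tau H\|\ll D_1(g)+D_2(g)$. The measure becomes $|\tau|^{d+r}dH$ times a continuous positive function of $\tau H$. The integrand is $O_M((1+\|H\|)^{-M})$, uniformly in $\tau$.

Put $\widehat\theta(\lambda)=\int_\n\theta(Y)\psi(-\tr(Y\lambda))\,dY$ and $\lambda_j(H)=[\Ad(u_j^{-1})H,e_j]^-$. By \eqref{move} and \eqref{phase},
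\[
\overline{\psi(\tau^{-1}\tr(\xi_jH))}\,W_{j,\tau}(a_\tau\exp\tau H)\longrightarrow\psi(Q_j(H))\,\widehat\theta(\lambda_j(H)).
\]
Since $\sum\xi_j=0$, dominated convergence gives the asymptotic formula of the proposition, where $c_k$ is a positive multiple of
\[
\int_\s\psi\big(Q_1(H)+Q_2(H)+Q_3(H)\big)\prod_j\widehat\theta(\lambda_j(H))\,dH .
\]

It remains to make this non-zero. The map $\lambda_j$ has the same kernel as $H\mapsto[H,\xi_j]^-$, so $(\lambda_1,\lambda_2)$ is injective by Lemma \ref{metric}(iii). Fix $\theta_0$ with $\widehat\theta_0\ge0$ and $\widehat\theta_0(0)>0$; in the non-archimedean case take the characteristic function of $\n(\mathcal O_k)$. Define $\theta$ by $\widehat\theta(\lambda)=\widehat\theta_0(\lambda/s)$. As $s\to0$, the integral divided by $|s|^{d+r}$ tends to $\int_\s\prod_j\widehat\theta_0(\lambda_j(H))\,dH>0$. Any sufficiently small $s$ will do.\qed

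\section{Rapid decay and mean square estimates}\label{s:estimates}

From now on $\tau\in F_\p$. We let $f$ denote one of the $f_j$, or its derivative by a fixed element of the archimedean enveloping algebra. Each such $f$ is bounded uniformly in $T$, satisfies \eqref{eigen} at $\p$, and has Whittaker function $W^\p W_{j,\tau}$ with $W^\p$ fixed. We write $f_U$ for the average of $f$ over $U(F)\backslash U(\A)$. A quantity is \emph{negligible} if it is $O_M(T^{-M})$ for all $M$. We fix a small $\varepsilon>0$.

\subsection{Rapid decay}

\begin{lem}\label{rapid}
Let $g\in\Y_c$ and $y_i=y_i(g)$. For every $M$,
\[
f(g)\ll_M(T/y_i)^M,\qquad f(g)-f_{U_i\cap U_{i+1}}(g)\ll_M\big(T/(y_iy_{i+1})\big)^M .
\]
\end{lem}

\begin{proof}
Let $U$ be one of the vector groups $U_i$ and $U_i\cap U_{i+1}$, and let $y$ be $y_i$ or $y_iy_{i+1}$ accordingly. Write $g=a_\infty\omega$ as in \S\ref{s:red}, and expand $u\mapsto f(ug)$ in a Fourier series on $U(F)\backslash U(\A)$. By \eqref{eigen}, the coordinates of the frequencies lie in a fractional ideal of norm $\asymp T^{-1}$. This is a lattice whose shortest vector has length $\gg T^{-1/[F:\Q]}$. Each root of $U$ is $\gg y^{1/[F:\Q]}$ on $a_\infty$, so the archimedean derivatives of order $M'$ of our function are $O(y^{-M'/[F:\Q]})$. Integration by parts bounds the sum of the non-constant terms by $O_M((T/y)^M)$. For $U=U_i$ the constant term vanishes by cuspidality.
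\end{proof}

For a large constant $C$, put
\[
S=\{g\in G(\A):\rho(g_\p)\le C|\tau|\}.
\]
This set is left invariant under the adelic stabilizer of $V_9$, and right invariant under $G(\A^\p)\exp(\tau\Lambda)$. Consider the condition
\begin{equation}\label{deep}
y_iy_{i+1}\gg T^{1+\varepsilon}\qquad\text{for }8\le i\le11 .
\end{equation}

\begin{lem}\label{localize}
\leavevmode
\begin{enumerate}
\item[(i)] If $g\notin S$, then $W_{1,\tau}(g_\p)W_{2,\tau}(g_\p)=0$. If in addition $g\in\Y_c$ satisfies \eqref{deep}, then $f_1(g)f_2(g)$ is negligible.
\item[(ii)] If $g\in S$ and $W_{j,\tau}(g_\p)\ne0$, then $g_\p$ lies in $\mathcal U=ZNa_\tau\exp(\tau\Lambda')$, where $\Lambda'=\varpi^{-m''}M_n(\mathcal O_\p)$ is fixed. The volume of $ZN\backslash\mathcal U$ is $O(\M)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (ii) and the first assertion of (i) follow from \eqref{supp} and Lemma \ref{metric}.

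Let $U=U_i\cap U_{i+1}$, and write $g_\p=ua\kappa$. The function $f_U$ is left $U(F_\p)$-invariant and satisfies \eqref{eigen}. As in the proof of \eqref{supp}, $f_U(g)\ne0$ implies that the entries of $\Ad(\kappa)\xi_j$ in the positions $(a',a)$ with $a<i<a'$ are $O(\tau)$. If $g\notin S$, Lemma \ref{metric}(i) shows that this fails for some $j\in\{1,2\}$ and some $i\in[8,11]$. Then $(f_j)_U(g)=0$, and Lemma \ref{rapid} applies.
\end{proof}

\subsection{Mean squares}
For $y=(y_1,\dots,y_r)$ with all $y_i\gg1$, let $\Y(y)$ be the box in $Z(\A)B(F)\backslash G(\A)$ defined by $y_i(g)\asymp y_i$, with arbitrary fixed constants. Put
\[
m_i=T/y_i,\qquad w_i=\begin{cases}i&(i\le9),\\ n-i&(i\ge10).\end{cases}
\]

\begin{lem}\label{mass}
We have
\begin{equation}\label{mass1}
\int_{\Y(y)}|f|^2\ll T^{r/2+\varepsilon}\M\prod_im_i^{n/2}.
\end{equation}
If $y$ satisfies \eqref{deep}, then, up to a negligible error,
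\begin{equation}\label{mass2}
\int_{\Y(y)\cap S}|f|^2\ll\M\prod_im_i^{5w_i/2}.
\end{equation}
\end{lem}

\begin{proof}
We use the unfolding identity
\begin{equation}\label{unfold}
\int_{Z(\A)Q(F)\backslash G(\A)}|f^\flat|^2\,\Phi=\int_{Z(\A)N(\A)\backslash G(\A)}|W_f|^2\,\Phi ,
\end{equation}
for $\Phi\ge0$ left invariant under $Z(\A)$, $Q(F)$ and $N(\A)$. When $Q$ is the stabilizer of $V_{n-1}$ or of $V_1$, and $f^\flat=f$, this is the Rankin--Selberg unfolding \cite{JS}.

It also holds when $Q$ is the stabilizer of $V_8\subset V_9\subset V_{10}$ and $f^\flat=f_{U'}$, where $U'=(U_8\cap U_9)(U_9\cap U_{10})$. To see this, apply Parseval's identity on the one-dimensional group $U_9/U'$. The constant term vanishes. The non-trivial characters form one $Q(F)$-orbit. The stabilizer of $\psi_j|_{U_9}$ is the group of rational points of $Z(P\times P')U_9$, where $P\subset\GL_9$ and $P'\subset\GL_{n-9}$ are the mirabolic subgroups with standard last row and standard first column, respectively. Now continue as in the usual unfolding, column by column in $P$ and then row by row in $P'$. At each step the constant term contains an integral over some $U_i(F)\backslash U_i(\A)$, and so vanishes. The non-trivial characters form one orbit, whose stabilizer is the next smaller mirabolic subgroup. This gives \eqref{unfold}.

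In all three cases the map $\Y(y)\to Z(\A)Q(F)\backslash G(\A)$ has fibers of bounded size, by \S\ref{s:red}.

Let $Q$ be the stabilizer of $V_{n-1}$, and let $\Phi=\prod y_i(g)^{is}$ with $s=1+\varepsilon/d$. The right side of \eqref{unfold} factors. The factor away from $\p$ is independent of $T$, and is finite because Rankin--Selberg integrals converge for $s>1$. At $\p$ we use (W3), Proposition \ref{local}, and the bound $y_i\ll T$ on the support. The local factor is thus $O(T^{\varepsilon-h+d/2})$. Hence
\[
\int_{\Y(y)}|f|^2\ll T^{\varepsilon-h+d/2}\prod_i y_i^{-i}=T^{r/2+\varepsilon}\M\prod_im_i^{i}.
\]
The stabilizer of $V_1$ gives the same bound with $\prod m_i^{n-i}$. The geometric mean of the two bounds is \eqref{mass1}.

For \eqref{mass2}, take the third choice of $Q$, and $\Phi=\mathbf 1_S\prod y_i(g)^{5w_i/2}$. This has the required invariance, because $\prod\alpha_i^{w_i}$ extends to a character of $Q$. Since $5w_i/2>i^*+1$, the factor away from $\p$ is finite by \eqref{conv}. By Lemma \ref{localize}(ii) the factor at $\p$ is $O(\M\prod T^{5w_i/2})$. Finally, $f-f^\flat$ is negligible on $\Y(y)$ by Lemma \ref{rapid}.
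\end{proof}

\subsection{Pointwise bounds}
Let $\Omega$ be the product of a fixed compact neighborhood of $1$ at the archimedean places, a fixed small compact open subgroup at the finite places other than $\p$, and $\exp(\tau\Lambda)$.

\begin{lem}\label{point}
Let $g\in\Y(y)$, where $1\ll y_i\le T^{1+\varepsilon}$ for all $i$. Then
\[
|f(g)|^2\ll T^{O(\varepsilon)}\M^{-1}\prod_im_i^{-2\sigma_i}\sum_{f'}\int_{[g\Omega]}|f'|^2 .
\]
Here $f'$ runs over a fixed finite set of archimedean derivatives of $f$, and $[g\Omega]$ is the image of $g\Omega$ in $Z(\A)B(F)\backslash G(\A)$.
\end{lem}

\begin{proof}
Each $|f'|$ is invariant under the finite part of $\Omega$. Modulo the center, $\Omega$ has volume $\asymp T^{-d-r/2}$. The Sobolev inequality at the archimedean places therefore bounds $|f(g)|^2$ by $T^{d+r/2}\sum\int_{g\Omega}|f'|^2$.

The fibers of $g\Omega\to[g\Omega]$, modulo the center, are bounded by the number of $\gamma\in B(F)/Z(F)$ in $Z(\A)g\Omega\Omega^{-1}g^{-1}$. Write $g=a_\infty\omega$, and normalize the last diagonal entry of $\gamma$ to be $1$. There are $O(1)$ choices for the diagonal. The entry at a positive root $\alpha$ lies in an adelic box of volume $O(\alpha(y)T^{-1/2})$, where $\alpha(y)$ is the corresponding product of the $y_i$. So the total factor is
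\[
T^{d+r/2}\prod_\alpha\big(1+\alpha(y)T^{-1/2}\big)=\M^{-1}\prod_im_i^{-i(n-i)}\prod_\alpha\Big(1+\frac{T^{1/2}}{\alpha(y)}\Big).
\]
If $\alpha$ involves $\alpha_i$, its factor on the right is $O(T^\varepsilon m_i^{1/2})$. The simple roots in $\alpha$ form an interval, and we choose $i$ to be an endpoint with the larger value of $i^*$. Each $i$ is chosen at most $2i^*$ times. So the last product is $O(T^{O(\varepsilon)}\prod m_i^{i^*})$.
\end{proof}

\section{Proof of Proposition \ref{top}}

Let $g\in\Y^{\rm top}$. The groups $U_i\cap U_{i+1}$ are normal in $N$, and their product is $[N,N]$. By Lemma \ref{rapid} and cuspidality, $f_j(g)$ differs by a negligible amount from
\begin{equation}\label{abelian}
(f_j)_{[N,N]}(g)=\sum_{t\in A(F)/Z(F)}W_{f_j}(tg).
\end{equation}
We claim that, up to a negligible error,
\begin{equation}\label{diag}
f_1(g)f_2(g)f_3(g)=\sum_{t\in A(F)/Z(F)}W_{f_1}(tg)W_{f_2}(tg)W_{f_3}(tg).
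\end{equation}
If $g\notin S$, this follows from Lemma \ref{localize}(i).

Let $g\in S$. By (W1), (W2) and Lemma \ref{localize}(ii), a non-zero term of \eqref{abelian} satisfies
\begin{equation}\label{finite}
(tg)_\p\in\mathcal U,\qquad y_i((tg)_v)\le C_v\quad\text{for all $i$ and all finite }v\ne\p ,
\end{equation}
where $C_v=1$ for almost all $v$. These conditions may be taken independent of $j$. Call $t$ \emph{admissible} if it satisfies \eqref{finite} and
\[
\prod_{v\mid\infty}\big(1+y_i((tg)_v)\big)\le T^{1/10}\qquad\text{for all }i .
\]
For $L\ge1$, the number of $t$ satisfying \eqref{finite} with all archimedean $y_i((tg)_v)\le L$ is $O((LT)^{O(1)})$, by \S\ref{s:red}. The rapid decay in (W1) then shows that the terms which are not admissible have negligible sum, in both \eqref{abelian} and \eqref{diag}.

Suppose $t$ and $t'$ are both admissible. The condition at $\p$ gives $\alpha_i(t')/\alpha_i(t)=1+O(\tau)$ in $F_\p$, and $y_i((tg)_\p)=T$. Therefore
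\[
\prod_v|\alpha_i(t)-\alpha_i(t')|_v\ll\frac{T^{1/5}\cdot T|\tau|}{y_i(g)}\le T^{-1/5}.
\]
For large $T$ the product formula forces $t=t'$. So there is at most one admissible $t$, and it is the same for $j=1,2,3$. This proves \eqref{diag}.

Integrate \eqref{diag} over $\Y^{\rm top}$. Since $\psi_1\psi_2\psi_3=1$, the result unfolds to the integral of $W_{f_1}W_{f_2}W_{f_3}$ over the part of $Z(\A)N(\A)\backslash G(\A)$ where all $y_i\ge T^{9/10}$. By Lemma \ref{localize} we have $y_i(g_\p)=T$ on the support of the integrand. So the integral equals
\[
\ell(W_{1,\tau},W_{2,\tau},W_{3,\tau})\int_{\substack{(ZN\backslash G)(\A^\p)\\ y_1,\dots,y_r\ge T^{-1/10}}}W_1^\p W_2^\p W_3^\p .
\]
By \eqref{conv} the second factor tends to $\ell^\p$. Proposition \ref{local} completes the proof.\qed

\section{Proof of Proposition \ref{rest}}

By Lemma \ref{rapid}, the set where some $y_i>T^{1+\varepsilon}$ makes a negligible contribution. Cover the rest of $\Y_c\smallsetminus\Y^{\rm top}$ by $O((\log T)^r)$ boxes $\Y(y)$. For each of them
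\[
T^{-\varepsilon}\le m_i\ll T\quad\text{for all }i,\qquad\max_im_i\gg T^{1/10}.
\]
On each box we bound $f_3$ by Lemma \ref{point}, and apply the Cauchy--Schwarz inequality to $f_1f_2$. If $\mu$ bounds the mean squares which then occur, the box contributes
\begin{equation}\label{holder}
\ll T^{O(\varepsilon)}\M^{-1/2}\mu^{3/2}\prod_im_i^{-\sigma_i}.
\end{equation}

\subsection{Boxes satisfying \eqref{deep}}
By Lemma \ref{localize}(i) we may restrict to $S$. Since $S\Omega=S$, we may take for $\mu$ the right side of \eqref{mass2}. For every $i$ we have $i^*\le w_i$ and $n-w_i\ge10$, so $\sigma_i\ge\frac92w_i$. Thus \eqref{holder} is
\[
\ll T^{O(\varepsilon)}\M\prod_im_i^{\frac{15}4w_i-\sigma_i}\ll T^{O(\varepsilon)}\M\prod_im_i^{-3/4}\ll T^{-3/40+O(\varepsilon)}\M .
\]

\subsection{The remaining boxes}
Here $m_im_{i+1}\gg T^{1-\varepsilon}$ for some $i\in[8,11]$. We take for $\mu$ the right side of \eqref{mass1}, and \eqref{holder} becomes
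\[
T^{3r/4+O(\varepsilon)}\M\prod_im_i^{3n/4-\sigma_i}.
\]
Recall that $\sigma_i=\frac12i^*(n-1-i^*)$. The exponent of $m_i$ equals $n/4+1$ for $i=1$ and $i=n-1$. For all other $i$ it is at most $3n/4-(n-3)<0$. For $8\le i\le12$ we have $i^*\ge8$, because $n\ge20$, and the exponent is at most $3n/4-4(n-9)$. The box therefore contributes $O(T^{\gamma+O(\varepsilon)}\M)$, where
\[
\gamma=\frac{3(n-1)}4+2\Big(\frac n4+1\Big)+\frac{3n}4-4(n-9)=\frac{149}4-2n\le-\frac{11}4 .
\]
Summing over the boxes, with $\varepsilon$ small enough, proves the proposition.\qed

\end{document}
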